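# The growth of the Fabrykowski–Gupta group and of the iterated monodromy group of $z^2+i$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In a group of intermediate growth it is usually much easier to prove that a ball is small than to prove that it is large. One general tool for the second task is entropy. Vershik's fundamental inequality $h\le l\cdot v$ ([1], see also [2]) bounds the entropy of a random walk by its drift and the logarithmic volume of the group, and [1] proposes to look for the measures that come closest to equality. That paper deals with exponential groups; for subexponential ones both sides vanish. At a finite radius, however, the comparison keeps its meaning, and a nearly extremal measure then determines the growth. In this note we construct such measures on two classical groups whose growth has remained unknown.

The first is the group of Fabrykowski and Gupta [3], which appeared soon after Grigorchuk's examples [4]. Bartholdi and Pochon [5] proved that its balls satisfy
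$$
c\,r^{\log 3/\log 6}\le \log |B(r)|\le C\,\frac{r(\log\log r)^2}{\log r}.
$$
The second is the iterated monodromy group of the polynomial $z^2+i$. Bux and Pérez [6] proved that it has subexponential growth, and a general theorem of Grigorchuk [7] gives $\log|B(r)|\ge c\sqrt r$. I know of no better published bounds. We prove that for both groups
$$
\log|B(r)|=\frac{r}{(\log r)^{1+o(1)}} .
$$
This determines the power of $r$ and the power of the logarithm. It does not determine $\log|B(r)|$ up to a constant factor; the remaining gap is given explicitly in Theorems 2 and 3.

The closest earlier work is that of Erschler [8]. She used random walks of positive entropy to place $\log|B(r)|$ between $r/\log^{2+\epsilon}r$ and $r/\log^{1-\epsilon}r$ for a non-torsion Grigorchuk group. The exponent $2$ there comes from the transience of a symmetric walk on $\mathbf Z$, so we need a different construction. Erschler and Zheng [9] later used random walks to find the growth exponent of the first Grigorchuk group. Bartholdi and Erschler [10, 11] obtained groups of prescribed intermediate growth as permutational wreath products.

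Our measures are not convolution powers. We build them scale by scale, multiplying conjugates of random elements of the previous scale so that their entropies add. Each factor is used only once, since even a constant loss per scale would destroy the estimate. The factors leave traces in the product which obstruct the later steps. We remove these traces by conditioning, after waiting until they carry a negligible share of the entropy.

Several ingredients are borrowed. The double commutator in Lemma 1 is the standard one from the theory of branch groups [12]. Substitutions that repeat one element on a whole level of the tree were used for the first Grigorchuk group in [10] and [9]. The branching subgroups in the examples are known [13, 14]. The upper bounds follow the pattern of [5, 6, 8]: there are few words that do not shorten when one passes to their sections.

## 2. Definitions

Let $G$ be a group with a fixed finite symmetric generating set. We write $|g|$ for the word length and $B(r)$ for the ball of radius $r$. Logarithms are binary. The letter $C$ and the symbol $O(\cdot)$ denote constants that depend only on the group and the data fixed with it; $C$ may change from line to line.

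**Definition 1.** *The logarithmic volume at radius $r$ is $v(r)=r^{-1}\log|B(r)|$.*

Write $H$ for Shannon entropy. If a random element $g$ always has length at most $r$, then
$$
H(g)\le r\cdot v(r). \tag{1}
$$
This is the finite-radius form of the fundamental inequality, and it is the form we shall use.

Let $X=\{0,\dots,d-1\}$, $d\ge2$. The words in $X$ form a rooted tree, and its automorphisms act on the right. The *section* $g_u$ of $g$ at a vertex $u$ is defined by $(uu')g=(ug)(u'g_u)$. We write $g=(g_0,\dots,g_{d-1})\pi$, where $\pi$ is the permutation of the first letter, and let $\sigma$ be the cycle $y\mapsto y+1$. Our conventions are $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$.

Let $u*g$ be the automorphism that acts as $g$ below $u$ and trivially elsewhere. The *diagonal* homomorphisms are
$$
\Delta^n(g)=\prod_{u\in X^n}u*g .
$$

**Definition 2.** *An automorphism $g$ carries $u$ rigidly to $u'$ if $ug=u'$ and $g_u=1$.*

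In this case $(u*h)^g=u'*h$ for every $h$.

The *adding machine* is $\tau=(1,\dots,1,\tau)\sigma$. It adds $1$ to a number written in base $d$ with the lowest digit first. Hence $\Delta^n(\tau)=\tau^{d^n}$, and any vertex of level $n$ is carried rigidly to any other by some $\tau^m$ with $|m|<d^n$.

**Definition 3.** *A finitely generated group $G$ of automorphisms of the tree has short diagonals if it contains $\tau$ and has a subgroup $K$ of finite index with the following properties.*

(A) *$y*g\in K$ for all $y\in X$ and $g\in K$.*

(B) *For each $g\in K$ the sequence $|\Delta^n(g)|/d^n$ is bounded.*

(C) *There are $q\in K$ and distinct vertices $w_\xi$, $\xi\in\mathbf Z/p$, $p\ge2$, of one level $\kappa$, such that $q$ carries each $w_\xi$ rigidly to $w_{\xi+1}$.*

**Theorem 1.** *If $G$ has short diagonals, then for every large $r$ there is a random element $g\in B(r)$ with*
$$
\frac{H(g)}{r}\ \ge\ \frac{2^{-C\sqrt{\log\log r}}}{\log r}.
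$$
*By* (1), *the same lower bound holds for $v(r)$.*

## 3. Proof of the theorem

Having finite index, $K$ is finitely generated and undistorted in $G$. The maps $\Delta^n$ and $g\mapsto y*g$ are endomorphisms of $K$. Therefore
$$
|\Delta^n(g)|\le Cd^n|g|,\qquad |u*g|\le C^n|g|\qquad (g\in K,\ u\in X^n). \tag{2}
$$
The element $[w_0*q,\,q]=(w_0*q^{-1})(w_1*q)$ satisfies (C) with the vertices $w_1w_\xi$. So we may assume that $q=[q_1,q_2]$ with $q_1,q_2\in K$. Put $W=\{w_\xi\}$.

For $A\subset X^n$ let $q_A=\prod_{u\in A}u*q$, and let $D_n=\max_A|q_A|$. We begin with a rough estimate, which will be needed only for $n$ of order $\log\log r$.

**Lemma 1.** *$D_n\le d^n\,2^{C\sqrt n}$ for all $n\ge1$.*

*Proof.* Let $k\ge\kappa$ and $y\in X^k$. Choose $m$ with $|m|<d^\kappa$ such that $q^{\tau^m}$ moves $y$. Consider the following word in one variable:
$$
\Omega(z)=\big[[z^{\tau^m},\,y*q_1],\,y*q_2\big].
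$$
It contains $z^{\pm1}$ four times, and $\Omega(1)=1$. For $z=q$, the inner commutator is the product of $y*q_1$ and an element supported below another vertex of level $k$. Hence $\Omega(q)=y*q$.

Substitute $z=q_A$, where $A\subset X^n$, and replace each constant in $\Omega$ by its image under $\Delta^n$. The result fixes level $n$. Its section is $y*q$ at the vertices of $A$ and $1$ at the others, so it equals $q_{Ay}$. By (2), $|q_{Ay}|\le4D_n+C^kd^n$.

Every subset of $X^{n+k}$ is a disjoint union of $d^k$ sets of the form $Ay$. Thus
$$
D_{n+k}/d^{n+k}\le 4D_n/d^n+C^k .
$$
Also $D_{n_0}/d^{n_0}\le C^k$ for $n_0<k$, by (2). Take $k=\max(\kappa,\lceil\sqrt n\,\rceil)$ and iterate at most $\sqrt n$ times. $\square$

**Remark.** The factor $4$ in this recursion is what we must avoid. In the next construction the variable is only conjugated, so it occurs once.

Fix a large integer $k$, and put $Y=X^{k-\kappa}$ and $N=|Y|=d^{k-\kappa}$. The constants $C$ will not depend on $k$. Write a vertex of level $lk$ as
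$$
u=z_1y_1\dots z_ly_l,\qquad z_m\in X^\kappa,\quad y_m\in Y.
$$
For $0\le s\le l-k$, let $V(s,l)$ be the set of such vertices with
$$
z_m=w_0\ \text{ for } s<m\le l-k,\qquad z_m\in W\ \text{ for } l-k<m\le l .
$$
The *address* of $u\in V(s,l)$ is $(z_1,\dots,z_s;\,y_1,\dots,y_l)$. There are $d^{\kappa s}N^l$ addresses. A *layer of type $(s,l)$* is an element
$$
\lambda=\prod_{u\in V(s,l)}(u*q)^{n(u)},\qquad n(u)\in\mathbf Z .
$$
We call the $n(u)$ its exponents. Layers have the following property:
$$
\text{if } l<l'\le l+k,\text{ a layer of type }(s,l)\text{ permutes }V(s,l')\text{ rigidly and preserves addresses.} \tag{3}
$$
Indeed, if $u'\in V(s,l')$ lies below $u\in V(s,l)$, then $u*q$ only moves the coordinate $z_{l+1}$ of $u'$ one step along $W$. This coordinate may be any element of $W$, since $l+1>l'-k$.

Consequently, a product of layers with a common $s$, whose indices $l$ differ by at most $k$, can be rearranged in increasing order of $l$. The rearrangement only permutes the exponents of each layer among vertices with the same address. Layers of equal type are then multiplied by adding their exponents.

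Let $j\ge2k$ and $s=j-2k+1$. Call an element *$j$-admissible* if it is given in the form
$$
g=\lambda_{j-k+1}\cdots\lambda_j ,
$$
where:

- $\lambda_l$ is a layer of type $(s,l)$ with exponents of absolute value at most $pN^{j-l}$;
- the exponents of $\lambda_j$, taken modulo $p$, depend only on the address.

The resulting function $f_g$ from addresses to $\mathbf Z/p$ is the *message* of $g$. It is determined by $g$ as an element of $G$. Indeed, by (3), if $u\in V(s,j)$ has address $\omega$, then $g$ sends $uw_0$ to a vertex ending in $w_{f_g(\omega)}$. The entropy of a random message is at most
$$
I_j=d^{\kappa s}N^j\log p=d^{\,jk-\kappa(2k-1)}\log p .
$$
Note that $I_{j+1}=d^kI_j$.

For $0\le i\le k$, we say that $g$ has *width $i$* if all exponents of $\lambda_l$ vanish for $l\le j-i$. For $1\le i\le k$, the *$i$-head* of $g$ is $\lambda_{j-k+1}\cdots\lambda_{j-i+1}$. The product of the remaining $i-1$ layers is its *$i$-tail*.

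An *$i$-family* is a sequence of $N$ admissible elements arranged in consecutive pairs, where the two members of each pair have the same $i$-head. If $N$ is odd, the unpaired last element must have width $i-1$.

**Lemma 2.** *Let $j\ge2k$ and $1\le i\le k$. Suppose we are given $d^\kappa$ $i$-families of $j$-admissible elements of length at most $R$. Then one can form a $(j+1)$-admissible element of width $i$ and of length at most*
$$
d^kR+2^{Ck}d^{(j+1)k},
$$
*whose message is the list of the $d^k$ given messages, up to fixed signs.*

*Proof.* Keep $s=j-2k+1$. For $y\in Y$, define a layer $h_y$ of type $(s,j+1)$ as follows. Its exponent is $\xi\in\{0,\dots,p-1\}$ at the vertices ending in $w_\xi y$, and $0$ at the vertices with $y_{j+1}\ne y$.

This description does not involve the first $sk$ letters, and $(j+1-s)k=2k^2$. So $h_y$ is the image under $\Delta^{sk}$ of a product of $p-1$ elements $q_A$ with $A\subset X^{2k^2}$. By (2) and Lemma 1,
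$$
|h_y|\le 2^{Ck}d^{(j+1)k}.
$$

Let $g$ be $j$-admissible and $\varepsilon=\pm1$. Each vertex of $V(s,j+1)$ lies below a vertex of $V(s,j)$, so its address has the form $(\omega,y_{j+1})$. By (3), $g^\varepsilon$ permutes $V(s,j+1)$ rigidly and preserves addresses. It changes $z_{j+1}=w_\xi$ into $w_{\xi+\varepsilon f_g(\omega)}$. Therefore
$$
[g^\varepsilon,h_y]=\big(h_y^{\,g^\varepsilon}\big)^{-1}h_y
$$
is a layer of type $(s,j+1)$. Its exponents are less than $p$ in absolute value. They vanish when $y_{j+1}\ne y$, and they are congruent to $\varepsilon f_g(\omega)$ at the address $(\omega,y)$.

Take one family and index it as $(g_y)_{y\in Y}$. Put $\varepsilon_y=-1$ for the first member of each pair and $\varepsilon_y=1$ otherwise. Then
$$
P=\prod_y\big(g_y^{\varepsilon_y}\big)^{h_y}=\prod_y g_y^{\varepsilon_y}\,[g_y^{\varepsilon_y},h_y]=\Big(\prod_yg_y^{\varepsilon_y}\Big)\lambda'_{j+1}.
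$$
By (3), $\lambda'_{j+1}$ is a layer of type $(s,j+1)$. Its exponents are less than $p$ in absolute value and are congruent to $\varepsilon_yf_{g_y}(\omega)$ at the address $(\omega,y)$.

In the bracket, the heads of each pair cancel. What remains is a product of $N$ tails and inverses of tails. Rearranging it, we obtain
$$
P=\lambda'_{j-i+2}\cdots\lambda'_{j+1},
$$
where $\lambda'_l$ has type $(s,l)$ and exponents of absolute value at most $pN^{j+1-l}$.

All these indices satisfy $l-k\ge s+1$. Hence $P$ is supported where $z_{s+1}=w_0$, and the other values of this coordinate are free for use. For $z\in X^\kappa$, choose $m$ with $|m|<d^\kappa$ such that $\tau^m$ carries $w_0$ rigidly to $z$, and put $\tau_z=\Delta^{sk}(\tau^m)$. Then $|\tau_z|\le Cd^{sk}$, and $V(s+1,l)$ is the disjoint union of the rigid images $V(s,l)\tau_z$.

Index the given families by $z\in X^\kappa$, form the corresponding elements $P_z$, and take
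$$
\prod_z P_z^{\tau_z}.
$$
The factors have disjoint supports. Their product is therefore $(j+1)$-admissible, has width $i$, and has the stated message. Its length is at most $d^k(R+2\max|h_y|)+2d^\kappa\max|\tau_z|$, which gives the required bound. $\square$

We can now prove Theorem 1.

*Proof.* We construct random $j$-admissible elements $g(j,i)$ of width $i$, for $j\ge2k$ and $0\le i\le k$. Put $g(j,0)=1$. For $i\ge1$, let $g(2k,i)$ be a single layer $\lambda_{2k}$ with exponents in $\{0,\dots,p-1\}$ and a uniformly distributed message.

To define $g(j+1,i)$ for $i\ge1$, apply Lemma 2 to the following random families. Each pair consists of two copies of $g(j,k)$ that share their $i$-head and are conditionally independent given it. Each unpaired element is a copy of $g(j,i-1)$. All the pairs and unpaired elements are independent of one another.

By Lemmas 1 and 2 and induction on $j$, there is a constant $C_0$ such that
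$$
|g(j,i)|\le R_j:=j\,2^{C_0k}d^{jk}. \tag{4}
$$

Write the entropy of the message of $g(j,i)$ as $(1-\delta_j(i))I_j$, so that $0\le\delta_j(i)\le1$. Let $\eta$ be the $i$-head of $g(j,k)$. It is specified by at most $2d^{(j-i+1)k}$ exponents, each taking at most $2pN^k+1$ values. Hence
$$
H(\eta)\le Ck^2d^{(j-i+1)k}\le \Lambda N^{-i}I_j,\qquad\text{where }\Lambda=2^{Ck}\ge1 .
$$
For a pair $(g,g')$ with common head $\eta$ we have
$$
H(f_g,f_{g'})\ge H(f_g,f_{g'}\mid\eta)=2H(f_g\mid\eta)\ge2H(f_g)-2H(\eta).
$$
Let $\theta=1/N$ if $N$ is odd and $\theta=0$ if $N$ is even. The entropies of independent parts add, and $I_{j+1}=d^kI_j$. So Lemma 2 gives
$$
\delta_{j+1}(i)\le(1-\theta)\big(\delta_j(k)+\Lambda N^{-i}\big)+\theta\,\delta_j(i-1). \tag{5}
$$

Put $\epsilon=(k+1)\Lambda N^{-k}$. We claim that
$$
\delta_j(i)\le j\epsilon+(i+1)\Lambda N^{-i}.
$$
This is clear for $i=0$ and for $j=2k$. If it holds for $j$, then $\delta_j(k)\le(j+1)\epsilon$, and the right side of (5) is at most
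$$
(1-\theta)(j+1)\epsilon+\Lambda N^{-i}+\theta j\epsilon+i\Lambda N^{-i}\le(j+1)\epsilon+(i+1)\Lambda N^{-i}.
$$
The claim follows.

Since $N^{-k}=d^{-k(k-\kappa)}$, we have $\epsilon\le2^{-k^2/2}/4$ for large $k$. Thus $\delta_j(k)\le1/2$ whenever $2k\le j\le2^{k^2/2}$. The message is a function of the group element, so for these $j$
$$
H(g(j,k))\ge I_j/2\ge 2^{-Ck}d^{jk}. \tag{6}
$$

Given a large $r$, take $k=\lceil\sqrt{2\log\log r}\,\rceil$, and let $j$ be the largest integer with $R_j\le r$. As $R_{2k}$ is bounded by a power of $\log r$, we have $2k\le j\le\log r\le2^{k^2/2}$. From $R_{j+1}>r$ we get $d^{jk}\ge2^{-Ck}r/\log r$. By (4) and (6), $g(j,k)$ is the required element. $\square$

## 4. Examples. Two groups of intermediate growth

We treat both groups in the same way, and first describe the two steps they have in common.

The first step is a change of coordinates that produces the adding machine. For $\gamma\in G$, define an automorphism $\rho$ by the recursion $\rho=(\gamma\rho,\rho,\dots,\rho)$, and write $\bar g=g^\rho$. Since $\rho=(0*\gamma)\Delta(\rho)$, the recursion for $\bar g$ is obtained by conjugating $g$ by $0*\gamma$ and then putting a bar on each section. In particular, if
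$$
\Phi(g)=(\gamma g\gamma^{-1},g,\dots,g),
$$
then $\overline{\Phi^n(g)}=\Delta^n(\bar g)$. So (B) for $\bar G$ is a bound on $|\Phi^n(g)|$. If a normal subgroup $K$ of $G$ satisfies (A), then so does $\bar K$.

The second step gives the upper bound. In each example $G$ is a quotient of the free product $F$ of the cyclic groups spanned by its generators, one of which is $a=\sigma$. The defining recursions make sense in $F$. Thus a reduced word $w\in F$ has sections $w_u\in F$, which we also write in reduced form.

Let $\ell(w)$ be the number of letters of $w$ other than $a^{\pm1}$, and put
$$
L_j=L_j(w)=\sum_{u\in X^j}\ell(w_u).
$$
These quantities are subadditive in $w$. They do not increase with $j$, because in both examples $L_1=L_0$ on the generators. A *break* of a word is a position that is among the first six, or whose letter differs from the letter six places earlier.

**Lemma 3.** *Suppose that for all $w\in F$ and $j\ge2$ the sections of $w$ at level $j$ have together $O(E)$ breaks, where*
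$$
E=L_{j-2}-L_{j+2}+d^j .
$$
*Then $v(r)\le C\log\log r/\log r$ for large $r$.*

*Proof.* Represent $g\in B(r)$ by a word $w$ with $L_0\le r$. The sum of the differences $L_{j-2}-L_{j+2}$ over all $j$ is at most $4r$. So for some $j$ with $d^j\le\sqrt r$ we have $E\le Cr/\log r$.

The element $g$ is determined by $j$, its action on level $j$, and the words $w_u$, $u\in X^j$. These words have total length at most $3r$. Specifying $j$, the action and the lengths of the words takes $O(\sqrt r\log r)$ bits. The words are then determined by their breaks and the letters at the breaks. This takes at most
$$
\log\sum_{m\le Cr/\log r}\binom{3r}{m}4^m=O\Big(\frac{r\log\log r}{\log r}\Big)
$$
further bits. $\square$

**Example 1. The Fabrykowski–Gupta group.** Here $d=3$, and $G$ is generated by the following two elements of order $3$:
$$
a=\sigma,\qquad t=(a,1,t).
$$

**Theorem 2.** *For the Fabrykowski–Gupta group and all large $r$,*
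$$
\frac{r}{\log r}\,2^{-C\sqrt{\log\log r}}\ \le\ \log|B(r)|\ \le\ C\,\frac{r\log\log r}{\log r}. \tag{7}
$$

*Proof.* For the lower bound we take $\gamma=a$ and check that $\bar G$ has short diagonals. Put $x=ta=(a,1,t)\sigma$. Conjugation by $0*a$ turns it into $(1,1,x)\sigma$, so $\bar x=\tau$.

Let $K=[G,G]$, a normal subgroup of index at most $9$. We have $t^a=(t,a,1)$ and $[t,t^a]=([a,t],1,1)$. The sections of $t$ and $t^a$ at $0$ generate $G$, so $0*K\subset K$. Conjugating by powers of $a$ gives (A).

To prove (B), put $x_1=at$ and $x_2=a^{-1}ta^{-1}$. Conjugation by $a$ permutes $x,x_1,x_2$, and $xx_2x_1=t^3=1$. Hence $\langle x,x_1\rangle$ is normal in $G=\langle a,x\rangle$ with cyclic quotient, and so it contains $K$. Using $x_1=(1,t,a)\sigma$, we compute
$$
x^3=(at,\,ta,\,ta)=\Phi(x),\qquad x_1^{-1}x^3x_1=(a^{-1}ta^{-1},\,at,\,at)=\Phi(x_1).
$$
Therefore $\Phi^n(x)=x^{3^n}$ and
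$$
|\Phi^{n+1}(x_1)|\le2|\Phi^n(x_1)|+2\cdot3^{n+1}.
$$
By induction $|\Phi^n(x_1)|\le6\cdot3^n$, and (B) follows.

For (C), note that $\bar a=(\bar a^{-1},1,\bar a)\sigma$. It carries $1$ rigidly to $2$, and hence moves $02\to11\to21\to02$ rigidly. The element $q=[t,a]=(a^{-1}t,a,t^{-1})$ lies in $K$, and $\bar q$ fixes the vertex $1$ with section $\bar a$. So (C) holds with the vertices $102,111,121$. Theorem 1 now gives the lower bound.

For the upper bound, let $w$ be a reduced word in $\mathbf Z/3*\mathbf Z/3$. Every subword $t^{\pm1}a^{-1}t^{\pm1}a\,t^{\pm1}$ makes two letters $t^{\pm1}$ adjacent in one of the sections, where they merge. So there are at most $L_0(w)-L_1(w)$ such subwords. It follows that
$$
\text{the exponents of }a\text{ in }w\text{ change sign at most }2\big(L_0(w)-L_1(w)\big)+3\text{ times.} \tag{8}
$$

Cut $w$ at these changes into pieces $w'$. Let $t_y$ be the conjugate of $t$ by a power of $a$ whose sections at $y,y+1,y+2$ are $t,a,1$. A piece has the form
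$$
w'=t_{y_1}^{e_1}\cdots t_{y_n}^{e_n}a^e,
$$
where the $y_m$ run cyclically through $\mathbf Z/3$ in one direction.

In each section of $w'$ the letters $t^{\pm1}$ and $a^{\pm1}$ alternate, so nothing cancels. The exponents of $a$ in the three sections are the three subsequences of $(e_m)$ with $m$ fixed modulo $3$. By (8) applied to these sections, $e_m\ne e_{m+3}$ for at most $2(L_1(w')-L_2(w'))+9$ values of $m$.

By subadditivity, the sum of $L_0(w')-L_2(w')$ over the pieces is at most $L_0(w)-L_2(w)$. Hence $w$ has $O(L_0(w)-L_2(w)+1)$ breaks. Applying this to every section at level $j$ verifies the hypothesis of Lemma 3. $\square$

**Example 2. The iterated monodromy group of $z^2+i$.** Here $d=2$, and $G$ is generated by three involutions (see [6, 14]):
$$
a=\sigma,\qquad b=(a,c),\qquad c=(b,1).
$$

**Theorem 3.** *The iterated monodromy group of $z^2+i$ satisfies* (7) *for all large $r$.*

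*Proof.* For the lower bound we take $\gamma=c$. Put $x=abc=(c,ab)\sigma$. Conjugation by $0*c$ turns it into $(1,x)\sigma$, so $\bar x=\tau$.

Let $K$ be the normal closure of $[a,b]$ and $[b,c]$. The element $b$ is central modulo $K$, and $(ac)^2=(b,b)$ has order $2$. So $K$ has index at most $16$. It contains
$$
[b,c]=([a,b],1)\qquad\text{and}\qquad [c,b^a]=([b,c],1).
$$
The sections of $b,c,b^a$ at $0$ generate $G$, and (A) follows as before.

To prove (B), we use the homomorphism $\chi\colon G\to\mathbf Z/2$ with $\chi(a)=\chi(c)=1$ and $\chi(b)=0$. It is well defined, because it counts modulo $2$ the vertices of levels $0$ and $2$ whose sections swap the first letter. The involution $\vartheta=(c,c)\sigma$ commutes with every $\Phi(g)=(g^c,g)$. So $\zeta(g)=\Phi(g)\vartheta^{\chi(g)}$ is a homomorphism. With $e=ac$, and using $(ab)^2=(ca,ac)$, we find
$$
\zeta(x)=x^2,\qquad \zeta(c)=a,\qquad \zeta(e)=abab=(xc)^2,\qquad \zeta(a)=ababa=x\,c\,e\,x^{-1}.
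$$
Thus $\zeta$ is an endomorphism of $G=\langle a,c,x\rangle$. These formulas give, by induction,
$$
|\zeta^n(x)|\le3\cdot2^n,\quad |\zeta^n(c)|\le5\cdot2^n,\quad |\zeta^n(e)|\le8\cdot2^n,\quad |\zeta^n(a)|\le10\cdot2^n .
$$
The subgroup $[G,G]$ contains $K$ and is preserved by $\zeta$, and on it $\zeta=\Phi$. This proves (B).

For (C), take $q=[a,b]=(ca,ac)$. Then $\bar q$ fixes the vertex $1$ with section $\overline{ac}=(\bar c,\overline{bc})\sigma$. Since $c=(b,1)$ and $bc=(ab,c)$, both $\bar c$ and $\overline{bc}$ fix $11$ rigidly. Hence $\bar q$ exchanges $1011$ and $1111$ rigidly. Theorem 1 gives the lower bound.

For the upper bound, fix $w$ and $j$, and let $E$ be as in Lemma 3. In the sections at level $n$, let $\alpha_n,\beta_n,\gamma_n$ be the total numbers of the letters $a,b,c$. Let $S_n$ and $T_n$ be the total numbers of the subwords $bcb$ and $aca$. Then $L_n=\beta_n+\gamma_n$, and the recursion gives
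$$
\alpha_{n+1}\le\beta_n,\qquad \gamma_{n+1}\le\beta_n,\qquad \beta_{n+1}\le\gamma_n .
$$

We first show that $bcb$ and $aca$ are rare. Call a maximal subword without $a$ a *block*. A block with $m+1$ letters $b$ has a section $c^{m+1}$, in which at least $m$ letters cancel. Hence $S_n\le L_n-L_{n+1}$.

At level $n$ there are at most $\alpha_n+2^n$ blocks. Exactly $\beta_n-S_n$ of them contain $b$, and at least $T_n$ do not. Therefore
$$
T_n\le\beta_{n-1}-\beta_n+S_n+2^n .
$$
Add these inequalities for $n$ and $n+1$. Since $\gamma_{n+1}\le\gamma_{n-1}$, we have $\beta_{n-1}-\beta_{n+1}\le L_{n-1}-L_{n+1}$. Doing this for $n=j-1$ and for $n=j$, we obtain
$$
S_n+T_n=O(E)\qquad\text{for } n=j-1,\ j,\ j+1. \tag{9}
$$

Now let $n$ be $j-1$ or $j$. By (9), the words at level $n$ consist of $O(E)$ exceptional letters and $O(E)$ pieces of the form
$$
P_1aP_2aP_3a\cdots,\qquad P_m\in\{b,\ bc,\ cb,\ cbc\}.
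$$
For these blocks $P_m=(\varphi(P_m),c)$, where $\varphi$ replaces $b$ by $a$ and $c$ by $b$. The two sections of a piece are therefore the reduced words
$$
\varphi(P_1)\,c\,\varphi(P_3)\,c\cdots\qquad\text{and}\qquad c\,\varphi(P_2)\,c\,\varphi(P_4)\cdots .
$$

The words at level $n+1$ are obtained by concatenating these with $O(E)$ other letters and reducing. Reduction removes a prefix and a suffix from each of them. In total it removes at most $L_n-L_{n+1}$ letters $b,c$, and hence $O(E)$ letters of all kinds.

Each $\varphi(P_m)$ contains exactly one $a$. The block between the letters $a$ of $\varphi(P_m)$ and $\varphi(P_{m+2})$ is one of $c,\ bc,\ cb,\ bcb$. It begins with $b$ exactly when $P_m$ ends with $c$, and it ends with $b$ exactly when $P_{m+2}$ begins with $c$. By (9) at level $n+1$, the blocks $c$ and $bcb$ occur only $O(E)$ times. So, with $O(E)$ exceptions:

(i) every block at level $n+1$ is $bc$ or $cb$;

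(ii) at level $n$, the block $P_m$ ends with $c$ if and only if $P_{m+2}$ does not begin with $c$.

Use (i) for $n=j-1$ and (ii) for $n=j$. With $O(E)$ exceptions, the blocks at level $j$ have length $2$ and satisfy $P_{m+2}=P_m$. The words at level $j$ therefore have $O(E)$ breaks, and Lemma 3 applies. $\square$

**Remark.** On both groups the measures of Theorem 1 are nearly extremal for (1). No measure on the same ball has an entropy larger by more than a factor $(\log r)^{o(1)}$.

Two questions remain. The first concerns the gap in (7).

A. IS THE GROWTH OF THESE TWO GROUPS EQUIVALENT TO $\exp(r/\log r)$?

The second concerns the group studied in [8], to which we have not been able to apply Theorem 1.

B. WHICH POWER OF THE LOGARITHM, BETWEEN $1$ AND $2$, GOVERNS THE GROWTH OF THAT GROUP?

*Summary.* We prove that in the Fabrykowski–Gupta group and in the iterated monodromy group of $z^2+i$, the ball of radius $r$ has $\exp\big(r/(\log r)^{1+o(1)}\big)$ elements. The lower bound holds for a class of groups acting on rooted trees. It comes from measures whose entropy per unit of length is nearly maximal.
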